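\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathrm{I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}

\title{Hyperk\"ahler Manifolds with an Irreducible Nodal Discriminant}
\author{Claude}
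\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact irreducible hyperk\"ahler manifold of dimension $2n\ge6$ with a Lagrangian fibration. Suppose that the discriminant is irreducible and that the general singular fibre has type $\cI_1$ and is ruled by curves of primitive class. If $n=3$, suppose also that $b_2(X)\ge6$. We prove that $X$ belongs to one of the known deformation types. For $n\ge4$ there is no condition on $b_2$, so the rigid case $b_2=4$ is excluded as well. We restrict the fibration to a general line and constrain its Mordell--Weil lattice by a Gaussian formula for the classes swept out by sections.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By an \emph{IHS manifold} we mean a simply connected compact K\"ahler manifold $X$ whose holomorphic two-forms are the multiples of a symplectic form $\sigma$. Its dimension is written $2n$. The known deformation types are Beauville's series $\mathrm{K3}^{[n]}$ and $\mathrm{Kum}_n$ and O'Grady's types $\mathrm{OG6}$ and $\mathrm{OG10}$.

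By the SYZ theorem~\cite{EM} and the theorem on bases of Lagrangian fibrations~\cite{OA,Liu}, an IHS manifold with an isotropic class deforms to one with a Lagrangian fibration $f\colon X\to\PP^n$. Fu, Wang and Zheng restricted $f$ to a line to prove $b_2\le8n+13$ for $n\ge5$~\cite{FWZ1}. They then proved $b_2\le23$ for $n\ge10$, with equality only for $\mathrm{K3}^{[n]}$~\cite{FWZ2}. The question behind these bounds is whether the list of known types is complete.

We answer it for the fibrations whose degenerations are simplest. A fibre has \emph{type $\cI_1$} if it is obtained from a $\PP^1$-bundle over an abelian variety by gluing two disjoint sections transversely. We call $f$ \emph{nodal} if the fibres over the general points of its discriminant $\Delta$ have type $\cI_1$, and some class $m\in H^2(X,\Z)$ has degree one on their rulings.

\begin{theorem}\label{thm:main}
Let $X$ be an IHS manifold of dimension $2n\ge6$ with a nodal Lagrangian fibration whose discriminant is irreducible. If $n=3$, assume that $b_2(X)\ge6$. Then $X$ is of type $\mathrm{K3}^{[n]}$, $\mathrm{Kum}_n$, $\mathrm{OG6}$ or $\mathrm{OG10}$.
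\end{theorem}

Nothing is assumed about the polarization type, or about the fibres over the singular locus of $\Delta$. Earlier recognition theorems assume that the fibres are Jacobians~\cite{Saw15}, or prescribe numerical invariants~\cite{DHMV,FWZ2}. A note of Engel and Marquand~\cite{EMar} outlines the ideas behind a classification of all IHS manifolds with $b_2\ge5$. In that range Theorem~\ref{thm:main} is a special case of the statement announced there, and our proof does not use it. The case $b_2=4$ lies outside that statement.

The proof runs as follows. The polarization of the fibres has degree $c=1$ or $c=n+1$, and $\kappa=\deg\Delta$ is $6n+18$ or $6n+6$ accordingly. The Mordell--Weil lattice $\Lambda$ over a general line has finite irreducible monodromy and contains roots. Evaluating sections at a point $b$, as the line through $b$ varies, produces subvarieties of the fibre $X_b$. This framework, and the passage from evaluation curves to a surface, appear in~\cite{FWZ2} for $n\ge6$ and $b_2\ge7$.

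We add three ingredients. First, the degrees of the evaluation cycles are polynomials on $\Lambda_\R$, and each has \emph{Gaussian mean one}. Second, the sections on the twists of $X$ are indexed by the shadow of $\Lambda$, and deformation theory bounds the divisors that they cover. Third, the evaluation cycles satisfy an integrality condition. Together these leave three possibilities for the root system of $\Lambda$. Type $A$ gives Beauville's series, type $E$ with $n=5$ gives $\mathrm{OG10}$, and $D_6$ with $n=3$ gives $\mathrm{OG6}$.

\begin{remark}
The theorem falls short of a full classification. It does not treat other discriminants, nor the manifolds with $b_2\le4$ that have no isotropic class. For $\mathrm{OG6}$ we show that a nodal fibration exists, but we neither need nor claim that its discriminant is irreducible.
\end{remark}

\section{Reduction to a lattice}\label{sec:reduction}

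In Sections~\ref{sec:reduction} and~\ref{sec:sections}, $f$ is nodal, $n\ge3$, and $\Delta$ may be reducible.

\subsection{The Riemann--Roch polynomial}

Put $\ell=f^*c_1(\cO(1))$ and $U=\PP^n\setminus\Delta$. Nodality and irreducibility of $\Delta$ persist under small deformations of $(X,f)$. We first pass to a very general such deformation~\cite{Mat16}. The forms $\sigma+zf^*\omega_{FS}$, $z\in\C$, define the \emph{twists} of $X$. They are IHS manifolds with the same fibres and the same abelian scheme of translations $A\to U$~\cite{AR,SV}. Passing to a twist, we assume that $\NS(X)_\Q=\Q\ell\oplus\Q m$. Then $X$ is projective and $m$ is relatively ample.

Scale the Beauville--Bogomolov--Fujiki form so that $q(\ell,m)=1$. Put $T=\langle\ell,m\rangle^\perp\subset H^2(X,\Z)$ and $t=b_2-2$. The Hodge structure $T_\Q$ is simple. Let $\theta$ be the restriction of $m$ to a smooth fibre. The monodromy invariants in the cohomology of this fibre are spanned by the powers of $\theta$~\cite{SY}.

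Let $E$ be the Riemann form of $\theta$ on $\LL=H_1(A_b,\Z)$. Let $\LL^\#\supset\LL$ be the dual lattice and $K=\LL^\#/\LL$, of order $c^2$. The local monodromy around $\Delta$ is
\begin{equation}\label{eq:PL}
 x\longmapsto x+E(v,x)v,\qquad E(v,\LL)=\Z,
\end{equation}
where $v$ is the vanishing cycle; the second equality says that $m$ has degree one on the rulings. Hence $K$ is constant. Also $V=\LL_\Q$ is absolutely irreducible. Indeed, the irreducible summand of $V_\C$ moved by~\eqref{eq:PL} is symplectic, and $V$ has only one invariant two-form up to a scalar.

Let $L$ be a general line, $Y=f^{-1}(L)$ and $\kappa=\deg\Delta$. The next lemma underlies Sawon's discriminant formula~\cite{Saw08}.

\begin{lemma}\label{lem:c2}
For any Lagrangian fibration with reduced fibres over $L$, the class $c_2(X)|_Y$ is the class of the critical scheme of $Y\to L$.
\end{lemma}
\begin{proof}
The Hamiltonian vector fields give a complex $f^*\Omega_{\PP^n}|_Y\to T_Y\to f^*T_L$. It is short exact off the critical scheme, which has codimension two. By reflexivity its only cohomology is a line bundle on that scheme, in the last position. The outer terms and the normal bundle of $Y$ are pulled back from a curve, so they do not contribute to $c_2$.
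\end{proof}

\begin{proposition}\label{prop:RR}
The lattice $(H^2(X,\Z),q)$ is even, and one of the following holds:
\[
 c=1,\quad\kappa=6n+18,\quad b_2\le n+17+\tfrac{12}{n+1};
 \qquad\text{or}\qquad
 c=n+1,\quad\kappa=6n+6,\quad b_2\le n+5.
\]
\end{proposition}
\begin{proof}
Translation by an element of $K$ is a birational automorphism of $X$. It fixes $\ell$ and sends $m$ to a class $m+j\ell$ of the same square. So it fixes $m$ and is regular. The lifts of these translations to $\cO(m)$ form a Heisenberg group. It acts on the vector bundle $f_*\cO(m)$, irreducibly on the fibres. Hence $f_*\cO(m)\simeq\cO(k)^{\oplus c}$ for some $k$. Computing $\chi(m+j\ell)$ shows that the Riemann--Roch polynomial is
\[
 \chi(x)=c\binom{q(x)/2+a}{n},\qquad a\in\Q .
\]
Its coefficients are positive~\cite{Jia}, so $a>n-1$, and $c\binom an=n+1$.

Write $a=u/w$ in lowest terms. The integer $\prod_{i=0}^{n-1}(u-iw)$ is prime to $w$, divides $(n+1)!$, and is at least $\prod_{i=0}^{n-1}(1+iw)$. The last product exceeds $(n+1)!$ if $w\ge3$, and exceeds $(n+1)!/8$ if $w=2$. So $w=1$, and $(a,c)$ is $(n+1,1)$ or $(n,n+1)$. Since $c<2^n$, integrality of $\chi(x)$ forces $q(x)\in2\Z$ for every integral $x$.

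By Lemma~\ref{lem:c2},
\begin{equation}\label{eq:c2}
 \int_Xc_2\,m^{n-1}\ell^{n-1}=(n-1)!\,c\,\kappa .
\end{equation}
Comparison with the second coefficient of $\chi$ gives $\kappa=12a-6(n-1)$. The bounds on $b_2$ are those of Beckmann and Song~\cite[Theorem~1.1 and \S2]{BS} for these two polynomials.
\end{proof}

We change $m$ by a multiple of $\ell$ so that $q(m)=0$. Then $H^2(X,\Z)=\langle\ell,m\rangle\oplus T$, and $q$ identifies curve classes with elements of $\langle\ell,m\rangle\oplus T^\vee$.

\subsection{The Mordell--Weil lattice}

\begin{lemma}\label{lem:noinv}
The local system $V$ has no invariants on $L'\cap U$, for any line $L'\not\subset\Delta$.
\end{lemma}
\begin{proof}
By the theorem of the fixed part, invariants would give a nonzero holomorphic section of $\Lie A=\Omega_{\PP^n}$ over $L'\cap U$ with constant Hodge norm. The dual norm of $w\in T_b\PP^n$ is the $L^2$-norm of $\iota_w\sigma$ on $X_b$. Since $X$ is compact and $\sigma$ is nondegenerate, this norm is bounded below by a fixed multiple of the Fubini--Study norm. Our section is therefore bounded and extends to $L'$. But $H^0(L',\Omega_{\PP^n}|_{L'})=0$.
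\end{proof}

Let $j\colon L\cap U\hookrightarrow L$, and put $N=H^1(L,j_*\LL)$ and $I=H^1(L,j_*\LL^\#)=H^1(L,R^1f_*\Z)$.

\begin{proposition}\label{prop:lattice}
The vanishing cycles generate $\LL$. The lattice $I=N/K$ is unimodular of rank $\kappa-4n$, and $T$ is a primitive sublattice. Its orthogonal complement $\Lambda$ is negative definite of type $(1,1)$.
\end{proposition}
\begin{proof}
Let $U_1$ be the union of $U$ and the general points of $\Delta$. The complement of $X_1=f^{-1}(U_1)$ has codimension at least two, so $H^1(X_1,\F_p)=0$. As $\ell$ is primitive, $H^2(U_1,\F_p)$ injects into $H^2(X_1,\F_p)$. The Leray sequence gives $H^0(U_1,R^1f_*\F_p)=0$ for all $p$. This is the first assertion. It implies that $I$ is torsion free and that $H^2(L,j_*\LL)=0$.

By~\eqref{eq:PL} the local coinvariants are torsion free, so $N$ modulo torsion is dual to $I$. Also by~\eqref{eq:PL}, $j_*\LL^\#/j_*\LL$ is the constant sheaf $K$. Hence $I=N/K$ is unimodular. Its rank is given by the Euler characteristic.

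Classes in $T$ vanish on all fibres over $U_1$, so they define elements of $I$. By the Fujiki relation, $T\to I$ is isometric. The map $H^1(U_1,R^1f_*\F_p)\to H^1(L,R^1f_*\F_p)$ is injective because $\pi_1(L\cap U)$ surjects onto $\pi_1(U)$. So a class of $T$ that is divisible by $p$ in $I$ is congruent modulo $p$ to a multiple of $\ell$, and hence lies in $pT$. Finally $h^{0,2}(I)=h^1(L,\Omega_{\PP^n}|_L)=1$, which gives the assertion on $\Lambda$.
\end{proof}

We reverse the sign of the form on $\Lambda$, write $|\alpha|^2$ for the norm, and put
\begin{equation}\label{eq:rank}
 r=\operatorname{rank}\Lambda=\kappa-4n-t,\qquad
 r\ge\begin{cases}n+3-\frac{12}{n+1}&\text{if }c=1,\\ n+3&\text{if }c=n+1.\end{cases}
\end{equation}
As $L$ moves, the monodromy group $W$ of $\Lambda$ is finite. It acts trivially on $\Lambda^\vee/\Lambda\simeq T^\vee/T$. It does not change if $L$ moves only in a general pencil; see~\cite[Lemma~3.1]{FWZ2}. By the global invariant cycle theorem, $T_\Q$ is the invariant part of $I_\Q$.

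Let $\Pi$ be a general plane. The Radon transform is an equivalence between perverse sheaves on $\Pi$ and on $\Pi^\vee$, modulo constant ones~\cite{Bry}. Applied to $V|_\Pi$, it gives two facts.
\begin{enumerate}
\item[(R1)] The group $W$ acts irreducibly on $\Lambda_\C$.
\item[(R2)] Let $C_b$ be the pencil of lines in $\Pi$ through $b$. As $b$ varies, $IH^1(C_b,\Lambda_\Q)$ is the sum of $V$ and a constant local system.
\end{enumerate}

\section{Sections over a general line}\label{sec:sections}

\subsection{Sections and the shadow}

The \emph{shadow} of $\Lambda$ is the set of $\alpha\in\Lambda_\Q$ with $2(\alpha,\lambda)\equiv|\lambda|^2\pmod2$ for all $\lambda\in\Lambda$. For a curve class $\beta$ with $\ell\cdot\beta=1$, let $X_\beta$ be the twist on which $\beta$ is a Hodge class. Thus $X_m=X$.

\begin{proposition}\label{prop:shadow}
Modulo $K$, the sections of $X_\beta$ over $L$ correspond equivariantly to the vectors $\alpha$ of a $W$-stable coset $S_\beta$ of $\Lambda$ in the shadow. Every coset occurs. A section $s$ has class in $\beta+\Z\ell$, and
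\[
 q([s])=|\alpha|^2-\kappa/12 .
\]
For $\alpha\in S_m$ we have $2\alpha\in\Lambda$ and $|\alpha|^2\equiv\kappa/12\pmod2$.
\end{proposition}
\begin{proof}
The smooth locus of $Y\to L$ is a torsor under $\Omega_{\PP^n}|_L/j_*\LL$. Since $H^2(L,j_*\LL)=0$, it has $C^\infty$ sections, and their homotopy classes form a torsor under $N$. The obstruction to making $s$ holomorphic is the class of $\bar\partial s$ in $H^1(L,\Omega_{\PP^n}|_L)=\C$, which is $\int_s\sigma$. A holomorphic representative is unique.

Write $[s]=m+\tau+k\ell$ with $\tau\in T^\vee$. Translation by an element of $N$ adds its projection to $\tau$. By Proposition~\ref{prop:lattice}, all $\tau$ occur. The section is holomorphic on $X_\beta$ exactly when $\tau$ is the $T^\vee$-component of $\beta$.

On that twist take $s$ as origin, and decompose $m|_Y=m_0+kF+\nu$ under the inversion. Here $F$ is a fibre, $m_0$ is invariant with $m_0\cdot s=0$, and $\nu\in\frac12I$ is anti-invariant. Multiplication by two is resolved by blowing up the critical locus, with exceptional divisor $\mathcal E$, and $[2]^*m_0=4m_0-\mathcal E$. The critical locus has numerically trivial normal bundle. Taking top powers gives
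\[
 \int_Ym_0^{n+1}=(n+1)!\,c\,\kappa/24 .
\]
By the Fujiki relation, $\int_Ym^{n+1}=0$ and $\int_Ym^nx=0$ for $x\in T$. The first equality gives
\begin{equation}\label{eq:height}
 \kappa/12+2k+\nu^2=0 .
\end{equation}
The second shows that $\nu=-\tau-\alpha$ with $\alpha\in\Lambda_\Q$. Hence $q([s])=2k+q(\tau)=|\alpha|^2-\kappa/12$.

As $s$ runs over all homotopy classes, $\nu$ runs over a coset of $I$. By~\eqref{eq:height}, $\nu^2$ is constant modulo two on this coset. So $2\nu$ is characteristic, and the coset projects onto the shadow. If $\tau=0$, then $2\alpha\in I\cap\Lambda_\Q=\Lambda$.
\end{proof}

\subsection{The Gaussian formula}

Fix a general $b\in U$, and let $P_b\simeq\PP^{n-1}$ be the space of lines through $b$. Let $\widetilde P$ be a smooth projective model of a Galois cover of $P_b$ on which the sections under consideration are single valued. Let $h$ be the pullback of the hyperplane class.

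Evaluation at $b$ gives morphisms $\varphi_\lambda\colon\widetilde P\to A_b/K=A_b^\vee$, additive in $\lambda\in\Lambda$. For $u\in H^1(A_b,\R)$, the class $[\lambda,u]=\varphi_\lambda^*u$ extends linearly to $\alpha\in\Lambda_\R$. Likewise $\varphi_\lambda^*\theta$ extends to a class $\theta_\alpha$ that is quadratic in $\alpha$. A section $s$ of $X_\beta$ with vector $\alpha$ also pulls $u$ back to $[\alpha,u]$. Indeed, the difference is independent of $s$, so it is Galois invariant, and $P_b$ is rational.

A holomorphic two-form on a family of rational curves comes from the parameter space. So the direction of the curves lies in the kernel of the pullback of $\sigma$ to any family of sections. Taking differences, the same holds for sections of $A$. As in~\cite[Lemma~3.3]{FWZ2}, this gives:
\begin{enumerate}
\item[(G)] At a point over $L$, the image of the differential of an evaluation map is annihilated by $T_bL\subset T_b\PP^n=(\Lie A_b)^\vee$.
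\end{enumerate}

For $1\le k\le n-1$ put
\[
 p_k(\alpha)=\frac{(n-k)!}{n!}\cdot\frac{\theta_\alpha^k\,h^{n-1-k}}{h^{n-1}},\qquad p=p_{n-1}.
\]
This is a nonnegative $W$-invariant form of degree $2k$. It vanishes exactly when the holomorphic forms $[\alpha,u]$ have generic rank less than $k$.

\begin{proposition}\label{prop:gauss}
Each $p_k$ has mean one for the standard Gaussian measure on $\Lambda_\R$.
\end{proposition}
\begin{proof}
Let $e_a$ be an orthonormal basis of $\Lambda_\R$, and let $E^{-1}$ be the form on $H^1(A_b,\R)$ dual to $E$. We claim that
\begin{equation}\label{eq:cov}
 \sum_a[e_a,u]\smile[e_a,u']=E^{-1}(u,u')\,h .
\end{equation}

Let $\mathcal S\to\widetilde P$ be the family of the curves $L\cap U$. Every section in the Mordell--Weil group extends to a section of $A$ over the smooth variety $\mathcal S$. Classes of $T$ come from $U$. So every $x\in I_\Q$ extends to a class $\tilde x\in H^1(\mathcal S,V)$.

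The diagonal of $\mathcal S\times_{\widetilde P}\mathcal S$, together with the polarization, defines a class $\delta$ of degree two with coefficients in $V\boxtimes V$. On a general fibre, the K\"unneth formula gives $\delta=\pm\sum\tilde x_i\boxtimes\tilde x^i$, where $x_i$ and $x^i$ are dual bases of $I_\Q$. This equality holds over a dense open subset of $\widetilde P$, since the fibres there have no cohomology in degrees zero and one. By Lemma~\ref{lem:noinv}, $V\boxtimes V$ has no invariants on any fibre. The Gysin sequence then extends the equality over all of $\widetilde P$.

Restrict to the section $(b,b)$. The classes of $T$ restrict to zero. The normal bundle of the diagonal restricts to the tautological bundle, of class $-h$. This proves~\eqref{eq:cov} up to a sign, which is fixed by the nefness of $\theta_\alpha$.

Write $\theta=\sum_{i=1}^nu_i\wedge u_i'$. By Wick's formula and~\eqref{eq:cov}, the mean of $\prod_{i\in J}[\alpha,u_i][\alpha,u_i']$ is $h^{|J|}$. So the mean of $\theta_\alpha^k$ is $k!\binom nkh^k$.
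\end{proof}

\subsection{Divisors covered by sections}

Put
\[
 \mu(\beta)=c\sum p(\alpha),\qquad\text{summed over }\alpha\in S_\beta\text{ with }|\alpha|^2=\kappa/12+q(\beta).
\]

\begin{proposition}\label{prop:mu}
The sections of class $\beta$ with $p(\alpha)>0$ cover a divisor $D_\beta\subset X_\beta$, possibly empty.
\begin{enumerate}
\item[\textup{(i)}] The divisor $D_\beta\cap X_b$ has class $\mu(\beta)\theta$. The degree of its Gauss map is the number of these sections over $L$. The exponent of $K$ divides the integer $\mu(\beta)$.
\item[\textup{(ii)}] If $q(\beta)<0$, then $\mu(\beta)\le2/|q(\beta)|$.
\item[\textup{(iii)}] If $q(\beta)=0$, then $\mu(\beta)\le\kappa$.
\item[\textup{(iv)}] If $c=1$, then $D_{m-\ell}$ is the unique divisor $\Theta$ of class $m-\ell$.
\item[\textup{(v)}] If $c=n+1$ and $n\ge5$, some $\alpha\in S_m$ has $|\alpha|^2\le(n+1)/2$ and $p(\alpha)>0$.
\end{enumerate}
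\end{proposition}
\begin{proof}
(i) The sections are leaves of the characteristic foliation of $D_\beta$, so exactly one passes through a general point. By (G), the tangent hyperplane to $D_\beta\cap X_b$ at that point determines the line. This gives the degree of the Gauss map. The class is a multiple of $\theta$, and its product with $\theta^{n-1}$ is $n!\,c^2\sum p(\alpha)$, whereas $\theta^n=n!\,c$. The divisor is $K$-invariant, so the commutator pairing of $\mu(\beta)\theta$ is trivial on $K$.

(ii) A general such section $R$ has $T_{X_\beta}|_R=\cO(2)\oplus\cO^{2n-2}\oplus\cO(-2)$. By the usual dimension count~\cite{AV}, its family deforms, and still covers a divisor, along the locus where $\beta$ stays a Hodge class. Let $X'$ be a very general point of this locus. Then $\NS(X')_\Q=\Q\beta$. Distinct prime divisors have nonnegative product under $q$, so $X'$ has at most one prime divisor $D'$, say of class $\mu'\beta$. Its limit contains $D_\beta$, so $\mu(\beta)\le\mu'$. For a general deformed curve $R'$, the map $\cO(-D')|_{R'}\to\Omega_{X'}|_{R'}$ is nonzero. Hence $\mu'|q(\beta)|=-D'\cdot R'\le2$.

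(iii) Take $X'$ as before. By~\cite{EM,OA,Liu} it has a Lagrangian fibration $f'$ over $\PP^n$ with $f'^*\cO(1)=d\beta$ for some $d\ge1$. It has a projective twist of Picard number two. So its singular fibres over a general line are reduced of type $\mathrm I$, $\mathrm{II}$, $\mathrm{III}$ or $\mathrm{IV}$~\cite[Corollary~1.2]{KOS}. The components of such a fibre $X'_s$ are conjugate, so their rulings have a common class $\delta_s\beta$.

The normalized components are flat $\PP^1$-bundles over tori $B_i$~\cite{HO}. From $\int_{X'_s}\ell^n=n!\,c\,d^n$ we get
\[
 \sum_i\int_{B_i}\ell^{n-1}=(n-1)!\,c\,d^n/\delta_s .
\]
The critical scheme in $X_s'$ has $e_s$ times this degree, where $e_s=1,2,\frac32,\frac43$ in the four types. This is the total Milnor number of the Kodaira curve divided by its number of components. Lemma~\ref{lem:c2}, equation~\eqref{eq:c2} and the Fujiki relation for $c_2$ give
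\begin{equation}\label{eq:weights}
 d\sum_se_s/\delta_s=\kappa .
\end{equation}
The divisors covered by curves of class $\beta$ are those with $\delta_s=1$. Their total class is therefore at most $\kappa\beta$, and their limit contains $D_\beta$.

(iv) The proof of Proposition~\ref{prop:RR} gives $f_*\cO(m-\ell)=\cO$. The resulting divisor $\Theta$ is prime of square $-2$. By~\cite{Mar} it is ruled by curves $R$ of class proportional to $m-\ell$, with $\Theta\cdot R\in\{-1,-2\}$. Integrality forces $[R]=m-\ell$, so the curves are sections over lines. By Lemma~\ref{lem:noinv} and the Lang--N\'eron theorem, a line through $b$ carries only countably many sections. Since $\Theta\cap X_b$ has dimension $n-1$, the lines that occur are dense in $P_b$. Hence $\Theta\subset D_{m-\ell}$, and (ii) gives equality.

(v) Take $\beta=m$ in (iii). Then $d=1$~\cite{KV,KOS}. The number $e_s$ is at most the rank of the local monodromy minus the identity. By~\cite[\S4]{FWZ1}, these ranks add up to at most $12n+11$. (That paper uses $b_2\ge5$ only to produce a fibration of Picard number two.) As $\kappa=6n+6$, equation~\eqref{eq:weights} shows that some $\delta_s$ is one.

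So $X'$ has a divisor covered by rational curves of class $m$. Its limit in $X$ has a component dominating $\PP^n$. This component is covered by sections over lines, of class $m-i\ell$ with $i\ge0$. We conclude as in (iv).
\end{proof}

\section{The root system}\label{sec:roots}

From now on $X$ satisfies the hypotheses of Theorem~\ref{thm:main}. Let $\Phi$ be the set of vectors of norm two in $\Lambda$.

\subsection{Irreducibility}

On $\Pi^\vee$ the local system $\Lambda$ is singular along two kinds of curves. The first is the dual curve of $\Delta\cap\Pi$. There two critical values with the same vanishing cycle collide, and the monodromy is the reflection in a root. We call these the \emph{tangent roots}. By (R1) they span $\Lambda_\Q$. The other curves are the lines $y^\vee$ dual to the singular points $y$ of $\Delta\cap\Pi$. Write $g_y$ for a meridian of $y^\vee$.

\begin{lemma}\label{lem:meridians}
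For $y\ne y'$, meridians $g_y$ and $g_{y'}$ chosen near $y^\vee\cap y'^\vee$ commute, and the images of $g_y-1$ and $g_{y'}-1$ are orthogonal. Every quotient of $W$ that kills the tangent reflections is abelian.
\end{lemma}
\begin{proof}
The line through $y$ and $y'$ is not contained in $\Delta$. On nearby lines, $g_y$ and $g_{y'}$ are induced by isotopies supported in disjoint discs. This proves the first assertion. A quotient as in the statement is a quotient of the fundamental group of the complement of the lines $y^\vee$, and its local groups are abelian. It is therefore also a quotient of the group of a generic perturbation of this arrangement, which is abelian by Zariski's theorem.
\end{proof}

\begin{lemma}\label{lem:irreducible}
The system of tangent roots has at most two components, and $\Phi$ is irreducible.
\end{lemma}
\begin{proof}
Suppose that one of these two systems is reducible. The group $W$ permutes its components transitively through an abelian group, so every nontrivial permutation moves all of them. The meridians on a pencil have product one. So at least two of them, $g=g_y$ and $g'$, give nontrivial permutations.

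Both $g-1$ and $g'-1$ have rank at least $r/2$. By Lemma~\ref{lem:meridians} both ranks equal $r/2$. This forces $g^2=1$ and $g'=-g$. Thus all nontrivial permutations given by meridians coincide, there are two components, and $-1\in W$.

Now suppose that $\Phi=2\Phi_1$, and put $r_1=r/2$. Then $\Lambda$ has no vector of norm one, since otherwise $\Lambda=\Z^r$ by (R1). Recall that $W$ acts trivially on $\Lambda^\vee/\Lambda$.

Assume first that $r_1\le6$. Then $\Lambda$ is larger than the root lattice, because $g$ acts nontrivially on the discriminant group of the latter. Each glue class has minimal norm at least three. This leaves $\Phi_1=A_5$ or $D_6$, with a single glue vector of norm $\frac32+\frac32$. In the first case $\det\Lambda=9$, and $-1$ acts nontrivially on $\Lambda^\vee/\Lambda$. In the second case $\Lambda^\vee$ contains a half-spin weight $x$ of the first component. Then $x-gx\in\Lambda$ although $(x,x-gx)=\frac32$. Both are contradictions.

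Assume next that $r_1\ge7$. We first show that the vanishing cycles near $y$ span a lattice of rank at most four. The point $y$ is general in a subvariety of codimension two, so $df$ has rank at least $n-2$ along $X_y$. The Hamiltonian flows therefore generate a commutative algebraic group whose orbits in $X_y$ have dimension at least $n-2$. A closed orbit $O$ is an abelian variety. Pulling back an ample class by the action shows that $H^1(X_y,\Q)\to H^1(O,\Q)$ is onto. Since $H^1(X_y,\Q)$ injects into the local invariants of $V$, the claim follows.

Take a small disc near $y$ in a nearby line, with vanishing cycles $v_1,\dots,v_k$. The cycles supported in the disc form the lattice $N_y=\ker(\Z^k\to\LL)$, of corank at most four. Their intersection form is the restriction of a unimodular triangular form on $\Z^k$. So modulo two it has rank at least $\operatorname{rank}N_y-4$. The image of $N_y$ in $I$ contains $(g-1)I$. Hence this rank is at least $r_1-4\ge3$.

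On the other hand, $T$ restricts to zero on the Lagrangian fibre $X_y$, because $T_\Q$ is simple. So the image of $N_y$ is orthogonal to $T$. It is also orthogonal to $(g'-1)I$. It therefore consists of vectors $x-gx$ with $x$ a weight of $\Phi_1$. The product of two such vectors is $2(x,x')$, which is even if $x$ lies in the root lattice. The weight lattice modulo the root lattice has at most two generators. So the form has rank at most two modulo two, a contradiction.
\end{proof}

\subsection{Classical types}

Let $Q$ and $P$ be the root and weight lattices of $\Phi$. For a $W$-orbit $\Omega$ of weights, let $P_\Omega$ be a smooth projective model of the associated cover of $P_b$.

\begin{lemma}\label{lem:lift}
The classes $[\eps,u]$, $\eps\in\Omega$, are induced by a morphism $\varphi\colon P_\Omega\to A_b^\vee$. On two sheets with $\eps-\eps'\in Q$, its values differ by $\varphi_{\eps-\eps'}$.
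\end{lemma}
\begin{proof}
The $\varphi_\lambda$ with $\lambda\in Q$ form an equivariant map to $P\otimes A_b^\vee$. A local logarithm $x$ of this map has monodromy $x\mapsto gx+\tau_g$ on the pencil $C_b$, where $\tau$ is a cocycle with values in $P\otimes\LL^\#$. It suffices to show that $\tau$ is a coboundary modulo $Q\otimes\LL^\#$. For then we can change the logarithm so that $\tau$ takes values in $Q\otimes\LL^\#$, and put $\varphi=(x,\eps)$.

A tangent meridian has a fixed point, so its $\tau_g$ is a multiple of its root. A root of $\Phi$ is primitive in $P$, so $\tau_g\in Q\otimes\LL^\#$. Thus $\tau$ defines a class in
\[
 H^1\Bigl(C_b\setminus\bigcup_yy^\vee,\;P/Q\Bigr)\otimes\LL^\# ,
\]
which is invariant as $b$ moves in $\Pi$. When $b$ circles a general point of $\Delta$, the first factor is not affected. So the class pairs to zero with every vanishing cycle. It vanishes by Proposition~\ref{prop:lattice}.
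\end{proof}

If $\Phi=A_r$, let $\eps_1,\dots,\eps_{r+1}$ be the projections of the standard basis of $\R^{r+1}$. The tangent roots span, so $W$ is $\mathfrak S_{r+1}$ or $\pm\mathfrak S_{r+1}$. If $\Phi=D_r$ with $r\ge5$, let $\eps_1,\dots,\eps_r$ be the standard basis. In both cases put $\Omega=W\eps_1\subset\{\pm\eps_i\}$.

\begin{proposition}\label{prop:curve}
In these cases one of the following holds.
\begin{enumerate}
\item[\textup{(i)}] The image of $\varphi$ is a curve.
\item[\textup{(ii)}] We have $n=3$, $\Lambda=D_6$, and $\theta$ has type $(1,2,2)$. The map $\varphi$ is birational onto a smooth surface $Z_b\subset A_b^\vee$ of type $(1,1,2)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The Gaussian mean of a quartic form is the sum of its values at the signed coordinate vectors, plus its average over the vectors $(\pm1,\dots,\pm1)$. This is checked on monomials. Proposition~\ref{prop:gauss} gives
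\[
 1=2\sum_ip_2(\eps_i)+\operatorname{avg}\,p_2\Bigl(\sum_i\pm\eps_i\Bigr).
\]

We claim that the average is positive. In type $A$ the vector $2\eps_1$ occurs in it, so otherwise both terms would vanish. In type $D$ suppose that the average is zero. Let $M_i$ be the matrix of the holomorphic forms $[\eps_i,u]$ on a general tangent plane. The $2\times2$ minors of $\sum\alpha_iM_i$ vanish at all sign vectors, so they have no mixed terms. Each $M_i$ has rank exactly two, being half the difference of two matrices of rank at most one, with $p_2(\eps_i)>0$. The vanishing of the mixed terms forces the $M_i$ to have a common image. They are then pairwise orthogonal non-isotropic vectors for the determinant on $2\times2$ matrices. This gives $r\le4$, a contradiction.

Hence $\rho=\sum_{\eps\in\Omega}p_2(\eps)$ satisfies $\rho<1$, and $\rho<\frac12$ if $W=\mathfrak S_{r+1}$. By monodromy invariance,
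\[
 \varphi_*(h^{n-3})=\rho\cdot\tfrac12E^{-1}\wedge E^{-1}\quad\text{in }H_4(A_b^\vee,\Z).
\]
If $\theta$ has type $(1,d_2,\dots,d_n)$, the class $\frac12E^{-1}\wedge E^{-1}$ has divisibility $d_2$. As $d_2^{n-1}\le c\le n+1$, we have $d_2=1$ except for the type $(1,2,2)$. So either $\rho=0$, which is (i), or the type is $(1,2,2)$ and $\rho=\frac12$.

In the latter case $\varphi_*[P_\Omega]$ is primitive of type $(1,1,2)$. So $\varphi$ is birational onto its image $Z_b$. By (G), the Gauss map of $Z_b$ has degree $|\Omega|\ge2r\ge12$. This degree is at most $Z_b^3=12$, with equality only if $Z_b$ is smooth. Thus $\Phi=D_6$ and $t=6$. There is no even unimodular lattice of signature $(2,4)$, so $\Lambda\ne\Z^6$ and $\Lambda=D_6$.
\end{proof}

In case (i), let $\Gamma$ be the curve in the Stein factorization of $\varphi$. Its Gauss map $\Gamma\to\PP(\Lie A_b)$ has nondegenerate image. By (G), $P_\Omega$ maps to the variety of pairs consisting of a point of $\Gamma$ and a hyperplane through its Gauss image. This map is birational, since $\alpha\mapsto[\alpha,-]$ is injective by (R1). Thus $\Omega$ is the set of points of $\Gamma$ over a general hyperplane. Moreover $\Gamma$ is the cover of $C_b$ defined by $\Omega$. By~\eqref{eq:cov},
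\begin{equation}\label{eq:curveclass}
 \varphi_*[\Gamma]=\frac1r\sum_{\eps\in\Omega}|\eps|^2\cdot E^{-1}.
\end{equation}

Two general points of $\Gamma$ lie over a general hyperplane. So $W$ is transitive on the pairs in $\Omega$ with distinct Gauss images. This fails for every block system of $\pm\mathfrak S_{r+1}$. Hence in type $A$ we have $W=\mathfrak S_{r+1}$, and the Gauss map is birational onto its image.

\subsection{The remaining possibilities}

\begin{proposition}\label{prop:three}
One of the following holds: $\Phi$ has type $A$; or $\Phi$ has type $E$, $c=1$ and $n=5$; or we are in case \textup{(ii)} of Proposition~\ref{prop:curve}.
\end{proposition}
\begin{proof}
\emph{Step 1: $c=1$ and $n=3$.} The theta divisor has Gauss degree at most six. By Proposition~\ref{prop:mu}(i) and (iv), $W$ has a nonzero orbit with at most six elements, so $r\le5$. If $\Phi$ were $D_4$ or $D_5$, all its roots would be tangent roots by Lemma~\ref{lem:irreducible}. Every nonzero orbit would then have at least eight elements. So $\Phi$ has type $A$. In all other cases $r\ge5$ by~\eqref{eq:rank}.

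\emph{Step 2: type $E$.} Here $\Lambda=Q$. The last assertion of Proposition~\ref{prop:shadow} shows that $\kappa/12\equiv0\pmod2$, or that $\Phi=E_7$ and $\kappa/12\equiv\frac32\pmod 2$.

If $c=1$, then $n\le6$ by~\eqref{eq:rank}. So $n=5$, or $n=4$ and $\Phi=E_7$. In the latter case $W$ contains $W(A_7)$. Its orbits on the vectors of norm $\frac32$ have at least $28$ elements. This exceeds the bound $4!$ on the Gauss degree of the theta divisor.

If $c=n+1$, then $n\le5$, so $n=3$. The minimal vectors of $E_6^\vee$, $E_7^\vee$ and $E_8$ form spherical $4$-designs. By Proposition~\ref{prop:gauss}, the average of $p=p_2$ over them is $|\alpha|^4/r(r+2)$. For the corresponding classes $\beta$ we find:
\[
\begin{array}{c|ccccc}
 \Phi&\text{vectors in }S_\beta&|\alpha|^2&q(\beta)&\mu(\beta)&\text{upper bound}\\ \hline
 E_6&27&4/3&-2/3&4&3\\
 E_7&56&3/2&-1/2&8&4\\
 E_8&240&2&0&48&24
\end{array}
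\]
Each row contradicts Proposition~\ref{prop:mu}(ii) or (iii).

\emph{Step 3: type $D$ with a curve as image.} We must exclude this case. Any two holomorphic forms $[\eps_i,u]$ with the same $i$ have zero product. So $p$ is a sum of squared norms of expressions that are multilinear of degree $n-1$ in the coordinates of $\alpha$. This has two consequences.

First, $p(\alpha)=0$ if $\alpha$ has fewer than $n-1$ nonzero coordinates. Second, the Gaussian mean of $p$ equals its average over the sign vectors. If $r\ne2n-2$, it also equals the average over the sign vectors of either parity. Hence for each of the two classes of half-spin vectors $(\pm\frac12,\dots,\pm\frac12)$,
\begin{equation}\label{eq:spin}
 \sum p(\alpha)=2^{r-2n+1}\qquad(r\ne2n-2).
\end{equation}
For $r=2n-2$ the two sums add up to one. The lattice $\Lambda$ is $D_r$ or is unimodular. Its shadow contains at least one half-spin class, and contains both if $\Lambda=D_r$. Since $T$ is even, $\Lambda=D_r$ unless $t\equiv4\pmod8$.

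\emph{Step 4: the case $c=n+1$.} Put $i=2n+2-r=t-4$. The half-spin sections have $q(\beta)=-i/4$. If $i\ne4$, then $\mu(\beta)\ge2^{3-i}c$ by~\eqref{eq:spin}, and $\mu(\beta)\ge2$ by Proposition~\ref{prop:mu}(i). For $i>0$ this contradicts $\mu(\beta)\le8/i$, because $c\ge4$. For $i=0$ it contradicts $\mu(\beta)\le\kappa=6c$.

If $i=4$, both half-spin classes occur. Their values of $\mu$ are at most two and have sum at least $c$. So $n=3$ and $r=4$, contrary to~\eqref{eq:rank}.

If $i<0$, then $t$ is $2$ or $3$, and $n\ge4$ by hypothesis. The vectors of $S_m$ have norm congruent to $(n+1)/2$ modulo two, which excludes the half-spin cosets. So $S_m\subset\Z^r$, and $n$ is odd. Proposition~\ref{prop:mu}(v) gives $\alpha$ with $p(\alpha)>0$ and at most $(n+1)/2<n-1$ nonzero coordinates. This contradicts Step~3.

\emph{Step 5: the case $c=1$, $n\ge4$.} By Proposition~\ref{prop:mu}(iv), some $\alpha$ of norm $(n-1)/2$ has $p(\alpha)>0$. Its coordinates cannot be integers, so $r\le2n-2$. If $r<2n-2$, the half-spin sections have $q(\beta)<-2$ and $0<\mu(\beta)<1$, which is impossible. Thus $r=2n-2$.

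The map $\eps\mapsto-\eps$ defines an involution of $\Gamma$. Let $\Gamma_0$ be the quotient and $g_0$ its genus. We claim that the Gauss map of $\Gamma_0$ is birational onto its image. Otherwise its fibres are blocks of size at least two, which are preserved by the tangent reflections. The monodromy of a hyperplane section of the image is a full symmetric group. It would be abelian by Lemma~\ref{lem:meridians}, although the image has degree at least $n-1\ge3$. So the image has degree $2n-2$. By Castelnuovo's bound $g_0\le n$, with equality only for a canonical curve.

Let $M=H^1(\Gamma,\Z)^-$. By~\eqref{eq:curveclass}, $\varphi^*\colon\LL\to M$ multiplies the form by two. By (R2), the orthogonal complement $M_0$ of its image is invariant under monodromy. The vanishing cycles are conjugate up to sign, and two of them have odd product. Hence each $\varphi^*v$ is primitive. If $x\in M$ has component $\varphi^*a$ in $\varphi^*V$, then~\eqref{eq:PL} gives $E(v,a)\in\Z$ for all $v$, so $a\in\LL$. Therefore $M=\varphi^*\LL\oplus M_0$.

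The polarization on $M$ has $g_0$ elementary divisors equal to two if $\Gamma\to\Gamma_0$ is ramified, and $g_0-1$ otherwise. The others equal one. It follows that the cover is ramified, $g_0=n$, and $M_0$ is unimodular. A Jacobian is indecomposable, so $M_0=0$, and there are exactly two branch points $z$ and $z'$.

Let $\eta$ be the line bundle defining the cover. The Gauss map is given by $|K_{\Gamma_0}+\eta|$, and its moving part is the canonical system. So $\eta$ is effective. Then $2\eta\sim z+z'$ makes $\Gamma_0$ hyperelliptic. This is impossible, since its canonical map is birational.
\end{proof}

\section{Reconstruction of the manifold}\label{sec:reconstruction}

Birational IHS manifolds are deformation equivalent~\cite{Huy}. So it suffices to identify a deformation of $X$ birationally.

\subsection{Type $A$}

\begin{lemma}\label{lem:surface}
If $\Phi$ has type $A$, the curves $\Gamma=\Gamma_b$ form a complete ample linear system $|H|=\PP^n$ on a K3 or abelian surface $S$. Moreover $\varphi$ identifies $A_b^\vee$ with $J(\Gamma_b)/\Pic^0(S)$.
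\end{lemma}
\begin{proof}
Let $\mathcal C$ be the total space of the curves $\Gamma_b$, of dimension $n+1$. Pull back the symplectic form of $A^\vee$ by $(r+1)\varphi$. A general point $x\in\Gamma_b$ determines, by the Gauss map, a hyperplane $\xi(x)$ through $b$. Over each general line through $b$ in $\xi(x)$, one of the sections passes through $x$. It is tangent to the kernel of the form. These sections fill a subvariety that maps birationally onto $\xi(x)$.

The form is nonzero, so it has rank two and these subvarieties are its leaves. The leaf space is a surface $S$ with a nonzero holomorphic two-form $\omega$ and a map $\xi$ to $(\PP^n)^\vee$. The $\Gamma_b$ are its hyperplane sections. Since their Gauss maps are birational, $\xi$ is birational onto a surface of degree $r+1$. Take for $S$ the minimal resolution of the normalization of this surface, and put $H=\xi^*\cO(1)$. By (R2) and the invariant cycle theorem,
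\[
 H^1(\Gamma_b,\Q)=V_b\oplus H^1(S,\Q).
\]

We show that $H$ is ample. Suppose that $\xi$ contracts a curve to a point. The dual hyperplane is not contained in $\Delta$, so the monodromy of $\Gamma_b$ around it is trivial. In a general pencil, the corresponding member has no $(-1)$-curve, by minimality and because $S$ is not uniruled. By the semistable reduction criterion it has compact type. A contracted leaf of its dual graph has positive genus. Its Jacobian is constant along the hyperplane, so it lies in $\Pic^0(S)$ by Lemma~\ref{lem:noinv}. It is then a principally polarized factor of every $J(\Gamma_b)$, which is absurd.

The forms in $V_b^{1,0}$ are the residues of $x\omega/x_b$, where $x$ is a linear form and $x_b$ defines $\Gamma_b$. They span the image of $H^0(K_S+H)$. So the divisor of $\omega$ lies in the base locus of $|K_S+H|$. If $H^2\ge5$ and this divisor is nonzero, Reider's theorem~\cite{Rei} gives a curve $D$ with $H\cdot D=1$ and $D^2=0$. This would be a smooth rational curve that moves, which is impossible. If $H^2=4$, then $n=3$ and $\Gamma_b$ has genus three. Its canonical system has no base points, so again $\omega$ has no zeros. Thus $K_S=0$, and Riemann--Roch gives $h^0(H)=n+1$.

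By~\eqref{eq:curveclass}, $\varphi^*$ embeds $\LL$ isometrically in $H_1(\Gamma_b,\Z)$. Each vanishing cycle remains primitive, by~\eqref{eq:PL}. By Lefschetz, these cycles generate the kernel of $H_1(\Gamma_b,\Z)\to H_1(S,\Z)$. So this kernel is $\LL$, which gives the last assertion.
\end{proof}

\begin{proposition}\label{prop:A}
If $\Phi$ has type $A$, then $X$ is of a known type.
\end{proposition}
\begin{proof}
A line $L$ through $b$ determines points $x_1,\dots,x_{r+1}\in\Gamma_b$. Write a vector of $S_m$ as $\sum a_i\eps_i$ with $a_i\in\Z$, and put $d=\sum a_i$. Each divisor $\sum a_i'x_i$ of degree $d$ gives a vector $\sum a_i'\eps_i\in S_m$, and hence a point of $X_b/K$. By Lemma~\ref{lem:lift}, this defines an isomorphism of torsors
\[
 \Pic^d(\Gamma_b)/\Pic^0(S)\simeq X_b/K .
\]
It depends rationally on $L\in P_b$, so it is independent of $L$.

If $S$ is a K3 surface, $X$ is therefore birational to the relative $\Pic^d$ of $|H|$. If $S$ is abelian, compare $X$ with a fibre of the sum map from the relative $\Pic^d$ to $S$. These two torsors under $A$ differ by a $K$-torsor over the function field of $\PP^n$. Both have local sections in codimension one. There the N\'eron models of $A$ and $A^\vee$ have connected fibres, so local sections of $A^\vee$ lift to $A$. The $K$-torsor is thus unramified in codimension one, and hence trivial.

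So $X$ is birational to a moduli space of sheaves on $S$ for a generic polarization, or to its Albanese fibre. For a primitive Mukai vector this has type $\mathrm{K3}^{[n]}$ or $\mathrm{Kum}_n$. Otherwise it has a resolution of O'Grady's type, or it is singular, locally factorial and terminal~\cite{KLS,PR}. In the last case it has no smooth symplectic model~\cite{Nam}.
\end{proof}

\subsection{Type $E$ in dimension ten}

In both remaining cases $\Lambda$ is a root lattice and $\kappa/12$ is even. Hence $S_m=\Lambda$. The sections with $\alpha=0$ have constant evaluation maps. They therefore come from rational sections of $f$, which form one $K$-orbit. Fix one of these, $P_0$. It is a section outside codimension two, with conormal bundle $T_{\PP^n}$. By Proposition~\ref{prop:shadow},
\begin{equation}\label{eq:zero}
 \cO(m)|_{P_0}=\cO(-\kappa/24).
\end{equation}

\begin{proposition}\label{prop:E}
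If $\Phi$ has type $E$, then $X$ is of type $\mathrm{OG10}$.
\end{proposition}
\begin{proof}
Here $n=5$ and $\kappa=48$, so $\cO(\Theta)|_{P_0}=\cO(-3)$. If $\Theta$ has multiplicity $k$ along $P_0$, its leading term is a nonzero section of $(\Sym^kT_{\PP^5})(-3)$. Hence $k\ge3$.

By Casalaina-Martin~\cite{CM}, an irreducible theta divisor in dimension five has multiplicity at most three. Equality occurs only for hyperelliptic Jacobians and for intermediate Jacobians of smooth cubic threefolds. In the hyperelliptic case the Gauss degree is $16$. By Lemma~\ref{lem:irreducible}, the tangent roots form one of the systems $E_6$, $E_7$, $E_8$, $A_7$, $A_8$, $D_8$, $2A_4$, $2D_4$. In each case every $W$-orbit in $\Phi$ has more than $16$ elements. By Proposition~\ref{prop:mu}, $A_b$ is therefore the intermediate Jacobian of a cubic threefold. That threefold is the projectivized tangent cone of its theta divisor~\cite{Bea}.

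Since $k=3$, the Euler sequence identifies the leading term with a cubic form on $(\PP^5)^\vee$. It defines a cubic fourfold $F$, and the tangent cone at $P_0(b)$ is the hyperplane section $F\cap b^\perp$. In particular $F$ has at most isolated singularities. Up to a quadratic twist, $A$ is its intermediate Jacobian fibration.

The monodromy around $\Delta$ is not scalar, so $\Delta$ parametrizes singular hyperplane sections. As $\Delta$ is not a hyperplane, it is the dual variety of $F$. Its degree is $48=3\cdot2^4$, so $F$ is smooth. Both families then have unipotent monodromy in codimension one, and the quadratic twist is trivial. Since $f$ has a rational section, $X$ is birational to the intermediate Jacobian fibration of $F$. This has an IHS model of type $\mathrm{OG10}$~\cite{LSV,Sac}.
\end{proof}

\subsection{Type $D_6$ in dimension six}

\begin{lemma}\label{lem:OG6}
Some manifold of type $\mathrm{OG6}$ has a nodal fibration that satisfies conclusion \textup{(ii)} of Proposition~\ref{prop:curve}. Its automorphisms acting trivially on $H^2$ act irreducibly on the base $\PP^3$.
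\end{lemma}
\begin{proof}
Consider O'Grady's fibration over $|2\Theta_S|$, where $(S,\Theta_S)$ is a very general principally polarized abelian surface~\cite{Rap}. Its discriminant consists of sixteen planes and a Kummer quartic. Over general points of these, the curves have one node, or are unions of two translates of $\Theta_S$. The fibres have type $\cI_1$ and $\cI_2$, respectively.

In both cases the first homology of the smooth part of the curve surjects onto $H_1(S,\Z)$. This is clear in the reducible case. In the other case the normalization, of genus four, would otherwise lift to an \'etale cover as a curve of square at most four. So $E(v,\LL)=\Z$ for the polarization $E$ of type $(1,2,2)$ induced from the Jacobian.

The lattice of $\mathrm{OG6}$ is the sum of three hyperbolic planes and $\langle-2\rangle^2$, and its normalized Fujiki constant is four~\cite{Rap}. Hence $\ell$ has divisibility one, and $E$ is the restriction of an integral class. On a very general deformation of the fibration, the rulings of an $\cI_2$ fibre are no longer Hodge classes. So each such fibre splits into two of type $\cI_1$, and the fibration becomes nodal.

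By Proposition~\ref{prop:lattice}, $\Lambda\oplus\langle2\rangle^2$ glues to a unimodular lattice of rank eight. If this were $\Z^8$, then $\Lambda$ would contain a vector of norm one, and would be $\Z^6$ by (R1). So it is $E_8$, and $\Lambda=D_6$. The weights $\eps_i$ lie in the shadow, so $\varphi$ is given by evaluating actual sections, and Lemma~\ref{lem:lift} is not needed. The proof of Proposition~\ref{prop:curve} and Steps 3 and 4 above do not otherwise use the irreducibility of $\Delta$. They give (ii).

Finally, translations by $S[2]$ act trivially on $H^2$, so they deform~\cite{MW}. They act irreducibly on $|2\Theta_S|$.
\end{proof}

\begin{proposition}\label{prop:D}
In case \textup{(ii)} of Proposition~\ref{prop:curve}, $X$ is of type $\mathrm{OG6}$.
\end{proposition}
\begin{proof}
Let $\mathcal M$ be the moduli space of abelian threefolds with a smooth divisor of type $(1,1,2)$, up to translation. It is irreducible of dimension seven. We show that the deformations of $(X,f,m)$ dominate $\mathcal M$.

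There is an inversion of $A_b^\vee$ that preserves every member of the pencil $|Z_b|$. It is a deck transformation of the Gauss map, so by (R1) it is $\eps\mapsto-\eps$. Exactly one of the four independent two-forms on $Z_b$ is anti-invariant. Now $H^2(Z_b,\Q)^-=IH^2(P_b,\Lambda_\Q)$. By the decomposition theorem for the projection from $b$, this is a summand of $IH^3(\PP^3,V)$, and hence of $H^4(X,\Q)$, up to a Tate twist. So its period is locally constant in $b$.

The Hodge structure on $H^4(X)$ comes from a representation of $\mathfrak{so}(T)$~\cite{LL}. For very general $X$, a simple summand of K3 type must therefore be isomorphic to $T_\Q$. So the period of $H^2(Z_b)^-$ determines that of $X$ up to countably many choices.

The deformations of $(X,f,m)$ form an algebraic family of dimension four, and $b\mapsto A_b$ is generically finite~\cite{Bak}. Hence the pairs $(X,b)$ dominate $\mathcal M$. Moreover, near a general point, the image of a base $\PP^3$ is a fibre of the period map of $H^2(Z)^-$.

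The same holds for the family of Lemma~\ref{lem:OG6}. A very general point of $\mathcal M$ thus gives a deformation $X_1$ of $X$ and a manifold $X_2$ of type $\mathrm{OG6}$. It also gives a local isomorphism $\gamma$ between their bases, covered by an isomorphism of polarized abelian schemes. We claim that $\gamma$ is linear.

On each $X_i$ we have $f_*\cO(m)=\cO^{\oplus4}$. By~\eqref{eq:zero}, all sections of $m$ vanish along $P_0$. Their differentials define a linear map
\[
 \partial_i\colon H^0(X_i,m)\longrightarrow H^0(\PP^3,T_{\PP^3}(-1))=\C^4 .
\]
The differential at $P_0(b)$ is the composite with $\C^4\to\C^4/b$.

For a general polarization of type $(1,2,2)$, the general member of the linear system is smooth, and the base locus is one $K$-orbit~\cite{NR}. So $\partial_2\ne0$. An automorphism of $X_2$ acting trivially on $H^2$ preserves $P_0$ after composition with an element of $K$. By Lemma~\ref{lem:OG6}, $\partial_2$ is therefore an isomorphism.

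For the same reason, the isomorphisms of abelian schemes extend to isomorphisms of fibres that respect $\cO(m)$ and $P_0$. The induced maps $\PP H^0(X_1,m)\to\PP H^0(X_2,m)$ respect the Heisenberg groups. They lie in a finite set, so they are constant. On $X_2$, the unique section that is singular at $P_0(b)$ is $\partial_2^{-1}(b)$. The corresponding section on $X_1$ is therefore unique and varies with $b$. Hence $\partial_1$ is an isomorphism, and $\gamma$ is linear.

After a linear change of coordinates, the two abelian schemes are thus isomorphic up to a quadratic twist. The twist is trivial by~\eqref{eq:PL}. Both fibrations have rational sections, so $X_1$ and $X_2$ are birational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The reductions of Section~\ref{sec:reduction} preserve the hypotheses and the deformation type. Proposition~\ref{prop:three} leaves three cases. They are settled by Propositions~\ref{prop:A}, \ref{prop:E} and~\ref{prop:D}.
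\end{proof}

\end{document}
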